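\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thrm}{Theorem}[section]
\newtheorem{lemma}[thrm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thrm]{Definition}
\theoremstyle{remark}
\newtheorem{rmrk}[thrm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\Om}{\Omega}
\newcommand{\nz}{\nabla_0}
\newcommand{\Dz}{\Delta_0}
\newcommand{\tX}{\tilde X}
\newcommand{\Osc}{\mathcal O}

\begin{document}

\title[Two-phase problems in Carnot groups]{Two-phase problems and the
Alt--Caffarelli--Friedman formula in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{free boundary problems, monotonicity formulas, Carnot groups}

\begin{abstract}
We show that in every non-abelian Carnot group the
Alt--Caffarelli--Friedman functional can blow up like a negative power of
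the radius, so that no almost monotonicity formula of this type holds.
We then study minimizers of the two-phase Bernoulli functional. In groups
of any step they are locally Lipschitz if the coefficients are H\"older
continuous. In contrast with the Euclidean case, in every non-abelian
group they can fail to be Lipschitz if the coefficients are only
continuous.
\end{abstract}
\maketitle

\section{Introduction}

The interface between two ideal fluids can be described as the zero set
of a minimizer of the two-phase Bernoulli functional
\begin{equation}\label{euc}
\int_\Om |\nabla u|^2+q_+\chi_{\{u>0\}}+q_-\chi_{\{u<0\}}\,dx,
\qquad \Om\subset\R^N .
\end{equation}
The study of this interface begins with the theorem of Alt, Caffarelli and
Friedman \cite{ACF} that minimizers are locally Lipschitz. The
coefficients $q_\pm\ge0$ need only be bounded and measurable (see also
\cite{DT}).

The proof in \cite{ACF} rests on a monotonicity formula. If $u_1,u_2$ are
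continuous, non-negative and subharmonic, with $u_1u_2=0$ and
$u_1(0)=u_2(0)=0$, then
\[
\Phi(r)=\frac1{r^4}\prod_{i=1}^2\int_{B_r}\frac{|\nabla u_i|^2}{|x|^{N-2}}\,dx
\]
is non-decreasing. Behind the formula is an inequality of Friedland and
Hayman \cite{FH}: two such functions, if non-zero and homogeneous, have
degrees whose sum is at least $2$. Most applications only use that $\Phi$
stays bounded as $r\to0$. Caffarelli, Jerison and Kenig \cite{CJK} showed
that this bound survives in situations where monotonicity is lost, and
such bounds are called \emph{almost monotonicity formulas}. Lipschitz
estimates which avoid the formula were obtained for nonlinear operators by
Dipierro and Karakhanyan \cite{DK} and by De Silva and Savin \cite{DS}.

The subject of this paper is the corresponding problem in a Carnot group
$G$ of homogeneous dimension $Q$. The gradient in \eqref{euc} is replaced
by the horizontal gradient $\nz$, subharmonicity refers to the
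sub-Laplacian $\Dz$, and
\begin{equation}\label{Phi}
\Phi(r)=\frac1{r^4}\prod_{i=1}^2\int_{B_r}\frac{|\nz u_i|^2}{d(0,x)^{Q-2}}\,dx ,
\end{equation}
where $d$ is the control distance, or an equivalent gauge.

For the one-phase problem in groups of step two, Lipschitz estimates are
proved in \cite{FFM} and \cite{FM}. For two phases the obstacle has been
the lack of a monotonicity formula. Ferrari and Forcillo \cite{FF} showed
that $\Phi$ need not be monotone in the Heisenberg group, and Ferrari and
Giovagnoli \cite{FG} extended this to other groups. Their examples come
from harmonic polynomials, for which $\Phi$ is bounded near $r=0$, and so
they leave room for a formula as in \cite{CJK}. Garofalo \cite{Gar} proved
one-phase monotonicity formulas for the right invariant gradient, and
asked whether an almost monotonicity formula is possible. To our knowledge
this question was open, and so was the Lipschitz continuity of two-phase
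minimizers, even in the first Heisenberg group and for constant $q_\pm$.

We settle both problems. In every non-abelian Carnot group we construct a
function $w$, homogeneous of degree less than one, whose positive and
negative parts are both non-zero and subharmonic. Hence the
Friedland--Hayman inequality fails, and $\Phi$ is unbounded for the left
invariant as well as for the right invariant gradient. Nevertheless, in
every Carnot group minimizers are locally Lipschitz when $q_\pm$ are
H\"older continuous. Some regularity of $q_\pm$ is really needed: in every
non-abelian group there is a minimizer, with $q_+$ continuous and positive
and $q_-=0$, which is not Lipschitz. In particular the theorem of
\cite{ACF}, in its original generality, holds in a Carnot group if and
only if the group is abelian.

Our starting point is an idea of Capogna and Citti \cite{CC}. In their
work on the horizontal mean curvature flow they obtain gradient bounds by
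differentiating the equation along right invariant vector fields $\tX$,
which commute with the left invariant ones. Such derivatives also appear
in the work of Danielli, Garofalo and Petrosyan \cite{DGP} on the obstacle
problem, and in \cite{Gar}. We differentiate the equation $\Dz u=\mu$ in
this way. The result is an exact formula: from one scale to the next, the
slope of $u$ at the origin in the direction $X_1$ changes by the integral
of $\tX_1\Gamma$ against $\mu$, where $\Gamma$ is the fundamental
solution. In $\R^N$ the kernel $\p_{x_1}\Gamma$ vanishes on the plane
$\{x_1=0\}$. In the first Heisenberg group, instead,
\[
\tX_1\Gamma=-c\,\frac{x_1(x_1^2+x_2^2)+4x_2t}{\big((x_1^2+x_2^2)^2+16t^2\big)^{3/2}},
\qquad c>0,
\]
and this takes both signs on the plane. Mass placed along a nearly flat
interface can therefore increase the slope at every scale. Both of our
examples exploit this effect.

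\medskip

The paper is organized as follows. In Section 2 we fix the notation, study
the sign of $\tX_1\Gamma$ and recall the basic estimates for minimizers.

In Section 3 we prove the Lipschitz estimate (Theorem \ref{lip}). As in
\cite{DS}, we distinguish between scales where the slope is bounded and
scales where it is large. At the latter we subtract a null Lagrangian, in
the spirit of the classical calibration arguments. This reduces the
functional to a small perturbation of the Dirichlet integral, and no
regularity theory for the free boundary is needed.

In Section 4 we construct the function $w$ (Theorem \ref{acf}). It is a
canonical potential, of the kind used for subharmonic functions of
non-integer order, whose mass lies where $x_1$ and $\tX_1\Gamma$ are both
positive.

In Section 5 we prove the existence of non-Lipschitz minimizers (Theorem
\ref{nonlip}).

We do not determine the smallest possible degree of $w$, nor the exact
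modulus of continuity of $q_\pm$ at which Lipschitz regularity is lost.

\section{Definitions and preliminary results}

\subsection{Carnot group structure}
A Carnot group is a simply connected nilpotent Lie group $G$ whose Lie
algebra has a decomposition $V^1\oplus V^2\oplus\cdots$ with
$[V^1,V^j]=V^{j+1}$. We fix an inner product on $V^1$ and an orthonormal
basis $X_1,\dots,X_m$. In exponential coordinates the identity is $0$,
Haar measure is Lebesgue measure, and $x_H=(x_1,\dots,x_m)$ denotes the
component of $x$ in $V^1$. The dilations $\delta_s$ multiply $V^j$ by
$s^j$, and $Q=\sum_j j\dim V^j$. A function is homogeneous of degree
$\alpha$ if $f\circ\delta_s=s^\alpha f$ for all $s>0$. We write $d$ for
the Carnot--Carath\'eodory distance, $B(x,r)$ for its balls, and
$B_r=B(0,r)$.

The left and right invariant horizontal fields are
\[
X_iu(x)=\tfrac{d}{ds}u(x\exp sX_i)\big|_{s=0},\qquad
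\tX_iu(x)=\tfrac{d}{ds}u(\exp(sX_i)\,x)\big|_{s=0}.
\]
They are divergence free, and $X_ix_j=\tX_ix_j=\delta_{ij}$ for
$i,j\le m$. Set $\nz=(X_1,\dots,X_m)$, $\tilde\nabla_0=(\tX_1,\dots,\tX_m)$
and $\Dz=\sum_iX_i^2$. Since left and right translations commute,
\begin{equation}\label{comm}
\tX_i\Dz=\Dz\tX_i .
\end{equation}
Harmonic and subharmonic mean $\Dz u=0$ and $\Dz u\ge0$ in the sense of
distributions. The spaces $W^{1,2}$ and $W^{1,2}_0$ are defined by means
of $\nz$. The usual chain rule holds in them, $\nz u=0$ a.e.\ on
$\{u=0\}$, and a function with locally bounded horizontal gradient is
locally Lipschitz for $d$. For these facts, and for the Poincar\'e and
Morrey inequalities, see \cite{HK} and the references there. For a ball
$B$ we let $F_B$ be the mean of $F$ on $B$, and
$\|F\|_B=(|B|^{-1}\int_B|F|^2)^{1/2}$. Constants denoted by $C$ depend
only on the group unless we say otherwise.

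If $h$ is harmonic in $B(x,r)$, $A\in\R^m$ and $0<\theta\le1/2$, then
\begin{equation}\label{harm}
|\nz h(x)-A|+\frac1\theta\sup_{B(x,\theta r)}|\nz h-\nz h(x)|
\le C\|\nz h-A\|_{B(x,r)} .
\end{equation}
This follows from the Poincar\'e inequality and the interior estimates for
$\Dz$ (see \cite{Fol}, \cite{BLU}), applied to the harmonic function
$h(y)-A\cdot y_H$ minus its mean.

The \emph{harmonic replacement} of $v$ in a ball $B$ is the harmonic
function $h\in v+W^{1,2}_0(B)$. For every $A\in\R^m$ it satisfies
\begin{equation}\label{pyth}
\|\nz v-A\|_B^2=\|\nz h-A\|_B^2+\|\nz(v-h)\|_B^2 .
\end{equation}

\subsection{A model group and its fundamental solution}\label{model}
Suppose that $G$ is not abelian. Choose a hyperplane
$\mathfrak h\subset V^2$, let
$Z=\exp(\mathfrak h\oplus V^3\oplus\cdots)$, and let $\pi:G\to H=G/Z$ be
the quotient map. Then $H$ is a Carnot group with first layer $V^1$, a
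one-dimensional second layer $\R T$, and homogeneous dimension $n=m+2$.
The map $\pi$ commutes with dilations, and
\begin{equation}\label{pull}
X_i(u\circ\pi)=(X_iu)\circ\pi,\qquad \tX_i(u\circ\pi)=(\tX_iu)\circ\pi .
\end{equation}
Both examples will be built on $H$ and pulled back to $G$.

The bracket of $H$ is a non-zero skew form on $V^1$. We choose the
orthonormal basis so that $[X_{2j-1},X_{2j}]=b_jT$ with $b_j>0$ for
$1\le j\le k$, while all other pairs of basis vectors commute. In the
coordinates $(x_H,t)$ of $H$,
\[
X_1=\p_{x_1}-\frac{b_1}2x_2\p_t,\qquad \tX_1=\p_{x_1}+\frac{b_1}2x_2\p_t .
\]

By \cite{Fol} and \cite[Chapter 5]{BLU} there is a unique function
$\Gamma$ on $H$, smooth away from $0$ and homogeneous of degree $2-n$,
with $-\Dz\Gamma$ equal to the Dirac mass at $0$. It is positive and
$\Gamma(x^{-1})=\Gamma(x)$. We set $\rho=\Gamma^{1/(2-n)}$, which is
comparable to $d(0,\cdot)$, and
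\[
K=\tX_1\Gamma,\qquad \Pi=\{x\in H:\ x_1=0\}.
\]
Integrals over $\Pi$ are taken with respect to $dx_2\cdots dx_m\,dt$.

By uniqueness, $\Gamma$ is invariant under every automorphism which acts
orthogonally on $V^1$. Examples are the rotations of the
$(x_1,x_2)$-plane, and the sign changes
\[
\sigma(x_H,t)=(\e_1x_1,\dots,\e_mx_m,\e_0t),\qquad
\e_i=\pm1,\quad \e_{2j-1}\e_{2j}=\e_0\ \ (j\le k).
\]
For the latter we obtain
\begin{equation}\label{signs}
(\tX_i\Gamma)\circ\sigma=\e_i\,\tX_i\Gamma .
\end{equation}
Let $S$ be the finite group of the sign changes with $\e_1=1$. For each
$2\le i\le m$, some element of $S$ has $\e_i=-1$.

\begin{lemma}\label{kernel}
The function $K$ is $S$-invariant, satisfies $K(-x_H,t)=-K(x_H,t)$, and is
positive at some point of $\Pi\setminus\{0\}$.
\end{lemma}

\begin{proof}
The first two statements are cases of \eqref{signs}. On the line
$\{x_H=e_2\}\subset\Pi$ rotation invariance gives $\p_{x_1}\Gamma=0$, so
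$K=\frac{b_1}2\p_t\Gamma$ there. Along this line $\Gamma$ is positive and
tends to $0$ as $t\to-\infty$. Hence $\p_t\Gamma>0$ somewhere on it.
\end{proof}

\subsection{Minimizers}
Let $G$ be any Carnot group and $\Om\subset G$ an open set. Let $q_\pm$ be
measurable functions with $|q_\pm|\le\Lambda$, and put
\[
J(u,U)=\int_U|\nz u|^2+q_+\chi_{\{u>0\}}+q_-\chi_{\{u<0\}}\,dx .
\]

\begin{dfn}
A function $u\in W^{1,2}_{loc}(\Om)$ is a \emph{minimizer} in $\Om$ if
$J(u,U)\le J(u+\psi,U)$ for all open sets $U\Subset\Om$ and all
$\psi\in W^{1,2}_0(U)$.
\end{dfn}

The following estimates are standard. We write
$\Osc(x,r)=\|\nz u-(\nz u)_{B(x,r)}\|_{B(x,r)}$.

\begin{lemma}\label{bmo}
Let $u$ be a minimizer in $\Om$.

(i) If $B(x,R)\Subset\Om$ and $r\le R$, then
$\Osc(x,r)\le C(\sqrt\Lambda+\Osc(x,R))$.

(ii) Suppose that $B(x,100r)\subset\Om$ and that $\Osc\le N$ on all balls
contained in $B(x,100r)$. Let $B=B(x,r)$ and $A=(\nz u)_B$. Then
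\[
\Big(\frac1{|B|}\int_B|\nz u-A|^6\Big)^{1/6}
+\frac1r\sup_{y\in B}|u(y)-u(x)-A\cdot(y_H-x_H)|\le CN .
\]

(iii) The function $u$ is continuous, and it is harmonic in $\{u\ne0\}$.
\end{lemma}

\begin{proof}
Let $h$ be the harmonic replacement of $u$ in $B(x,r)$. Minimality and
\eqref{pyth} give $\|\nz(u-h)\|^2_{B(x,r)}\le2\Lambda$. By \eqref{harm}
and \eqref{pyth},
\[
\Osc(x,\theta r)\le C\theta\,\Osc(x,r)+C\theta^{-Q/2}\sqrt\Lambda .
\]
Fixing $\theta$ with $C\theta\le1/2$ and iterating, we get (i).

In (ii), the John--Nirenberg inequality in doubling spaces \cite{Buc}
bounds the $L^p$ mean of $\nz u-A$ by $C_pN$ for every $p<\infty$.
Morrey's inequality with $p>Q$ then gives continuity and the pointwise
bound. Finally, a small perturbation supported in $\{u\neq0\}$ does not
change the sign of $u$, and (iii) follows.
\end{proof}

\section{Lipschitz estimates}

In this section $G$ is an arbitrary Carnot group. We assume that
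$|q_\pm|\le\Lambda$ and
\begin{equation}\label{dini}
|q_\pm(x)-q_\pm(y)|\le\omega(d(x,y)),\qquad
I:=\int_0^1\sqrt{\omega(r)}\,\frac{dr}r<\infty,
\end{equation}
with $\omega$ non-decreasing. This holds for H\"older continuous
coefficients.

\begin{thrm}\label{lip}
If \eqref{dini} holds and $u\in W^{1,2}(B_2)$ is a minimizer in $B_2$, then
\[
\|\nz u\|_{L^\infty(B_1)}\le C\big(\|\nz u\|_{L^2(B_2)}+\sqrt\Lambda+I\big).
\]
In particular minimizers are locally Lipschitz with respect to $d$.
\end{thrm}

Fix a point $x_0$ and write $B(r)=B(x_0,r)$ and $q^0_\pm=q_\pm(x_0)$. For
$A\in\R^m$ with $|A|^2>2\Lambda$ define
\[
\lambda_\pm(A)=\Big(1+\frac{q_\pm^0}{|A|^2}\Big)^{1/2},\qquad
T_A(s)=\frac{s^+}{\lambda_+(A)}-\frac{s^-}{\lambda_-(A)},
\]
where $s^\pm=\max(\pm s,0)$. Note that $1/2\le\lambda_\pm\le2$. We measure
the distance of $u$ from a two-plane solution by
\[
E(r,A)=\|\nz T_A(u)-A\|_{B(r)} .
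\]

\begin{lemma}\label{decay}
There are $\theta\in(0,1/2]$ and $L_0\ge2$, depending only on $G$, with
the following property. If $u$ is a minimizer in $\Om$, $B(r)\Subset\Om$
and $|A|>L_0(\sqrt\Lambda+E(r,A))$, then there is $A'\in\R^m$ such that
\[
|A'-A|\le CE(r,A),\qquad
E(\theta r,A')\le\tfrac12E(r,A)+C\sqrt{\omega(r)} .
\]
\end{lemma}

\begin{proof}
{\bf 1.} Put $E=E(r,A)$, $\lambda_\pm=\lambda_\pm(A)$ and
$\e=\Lambda/|A|^2\le L_0^{-2}$. Let $\beta(s)$ be equal to $\lambda_+^2$,
$\lambda_-^2$, $1$ for $s>0$, $s<0$, $s=0$ respectively, so that
$|\beta-1|\le\e$. If $z\in W^{1,2}(B(r))$ and $v=T_A(z)$, then almost
everywhere
\begin{multline}\label{null}
|\nz z|^2+q_+^0\chi_{\{z>0\}}+q_-^0\chi_{\{z<0\}}+|A|^2\\
=\beta(v)|\nz v-A|^2+2A\cdot\nz\big(\lambda_+^2v^+-\lambda_-^2v^-\big).
\end{multline}
Indeed, on $\{\pm z>0\}$ both sides equal
$\lambda_\pm^2(|\nz v|^2+|A|^2)$, and on $\{z=0\}$ both equal $|A|^2$. The
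integral of the last term in \eqref{null} does not change if we add to $v$
an element of $W^{1,2}_0(B(r))$.

\medskip
{\bf 2.} Now let $v=T_A(u)$, and let $h$ be the harmonic replacement of
$v$ in $B(r)$. Since $T_A^{-1}$ is Lipschitz, $T_A^{-1}(h)-u$ belongs to
$W^{1,2}_0(B(r))$. We compare $u$ with $T_A^{-1}(h)$, freeze the
coefficients and apply \eqref{null} to both functions. This gives
\[
(1-\e)\|\nz v-A\|^2_{B(r)}\le(1+\e)\|\nz h-A\|^2_{B(r)}+2\omega(r).
\]
By \eqref{pyth} we have $\|\nz h-A\|_{B(r)}\le E$, and
\[
\|\nz(v-h)\|^2_{B(r)}\le2\e E^2+2\omega(r).
\]
Let $A'=\nz h(x_0)$. From \eqref{harm} we obtain $|A'-A|\le CE$ and
\begin{equation}\label{d1}
\|\nz v-A'\|_{B(\theta r)}\le
C\theta E+C\theta^{-Q/2}\big(\sqrt\e\,E+\sqrt{\omega(r)}\big).
\end{equation}

\medskip
{\bf 3.} It remains to replace $T_A$ with $T_{A'}$. If $L_0$ is large then
$|A'-A|\le|A|/2$, and differentiation of $1/\lambda_\pm$ shows that
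\[
|\lambda_\pm(A')^{-1}-\lambda_\pm(A)^{-1}|\le C\Lambda|A|^{-3}E .
\]
Moreover $\|\nz u\|_{B(r)}\le2(|A|+E)\le4|A|$. Hence
\begin{equation}\label{d2}
\|\nz T_{A'}(u)-\nz v\|_{B(\theta r)}\le C\theta^{-Q/2}\e E .
\end{equation}
We add \eqref{d1} and \eqref{d2}, and choose first $\theta$ small and then
$L_0$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lip}]
Let $N>\|\nz u\|_{L^2(B_2)}+\sqrt\Lambda+I$, and let $x_0\in B_1$ be a
Lebesgue point of $\nz u$. Put $\bar A(r)=(\nz u)_{B(r)}$. By Lemma
\ref{bmo}(i), for $r\le1/2$ we have
\[
|\bar A(1/2)|\le CN,\qquad \Osc(x_0,r)\le CN,\qquad
|\bar A(r/2)-\bar A(r)|\le CN .
\]
Let $L\ge2$ be a constant to be chosen in terms of $G$. If
$|\bar A(2^{-i})|<LN$ for all $i\ge1$, then $|\nz u(x_0)|\le LN$.

Otherwise let $r_0=2^{-i}$ be the largest dyadic radius at which this
fails, and put $A_0=\bar A(r_0)$. Then $LN\le|A_0|\le(L+C)N$, and
\[
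E(r_0,A_0)\le\Osc(x_0,r_0)+C\Lambda|A_0|^{-2}\|\nz u\|_{B(r_0)}\le CN,
\]
with $C$ independent of $L$. Put $r_j=\theta^jr_0$, and note that
$\sum_j\sqrt{\omega(r_j)}\le CI$. As long as Lemma \ref{decay} applies, it
produces vectors $A_j$ such that $E_j=E(r_j,A_j)$ satisfies
\[
E_{j+1}\le\tfrac12E_j+C\sqrt{\omega(r_j)},\qquad |A_{j+1}-A_j|\le CE_j .
\]
Summing, we find $\sum_jE_j\le C_1N$ and $|A_j-A_0|\le C_1N$, where $C_1$
depends neither on $L$ nor on the number of steps. If
$L>C_1+L_0(1+C_1)$, the hypothesis of the lemma therefore holds at every
step. We conclude that
\[
\|\nz u\|_{B(r_j)}\le2(|A_j|+E_j)\le CN\qquad\text{for all }j,
\]
and so $|\nz u(x_0)|\le CN$.
\end{proof}

\section{Construction of homogeneous subsolutions}

The estimate just proved does not come from a bound on the functional
\eqref{Phi}. In this section we show that there is no such bound.

\begin{thrm}\label{acf}
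Let $G$ be a non-abelian Carnot group. For every $\alpha<1$ sufficiently
close to $1$ there is a continuous function $w\in W^{1,2}_{loc}(G)$,
homogeneous of degree $\alpha$, such that $u_1=w^+$ and $u_2=w^-$ are both
non-zero and subharmonic in $G$. For this pair
\[
\Phi(r)=c\,r^{-4(1-\alpha)},\qquad 0<c<\infty,
\]
and the same is true if $\nz$ is replaced with $\tilde\nabla_0$ in
\eqref{Phi}.
\end{thrm}

\begin{rmrk}
The last assertion is a matter of scaling. It remains true if $d(0,x)$ is
replaced with any homogeneous norm. One may also insert a bounded weight
of degree zero which is positive on a dense open set, such as the squared
horizontal gradient of a smooth gauge. Thus none of these variants admits
an almost monotonicity formula, and the question in \cite{Gar} has a
negative answer.
\end{rmrk}

\begin{proof}
{\bf 1.} We work first on the group $H$ of Section \ref{model}. The set
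\[
\mathcal C=\{x:\ x_1>0,\ K(x)>0\}
\]
is open, and invariant under $S$ and under dilations. By Lemma
\ref{kernel} it is not empty.\footnote{This is the step which fails in
$\R^N$, where $x_1\p_{x_1}\Gamma\le0$.} Choose a non-zero, $S$-invariant
function $g\ge0$, smooth on $H\setminus\{0\}$ and homogeneous of degree
zero, whose support in $\{\rho=1\}$ is a compact subset $F$ of
$\mathcal C$. For $1/2\le\alpha<1$ put $f=g\rho^{\alpha-2}$ and
\begin{equation}\label{pot}
w(x)=\int_H\big[\Gamma(y^{-1})-\Gamma(y^{-1}x)\big]f(y)\,dy .
\end{equation}

Since $\Gamma(y^{-1})=\Gamma(y)$, we have
$(X_i\Gamma)(y^{-1})=-\tX_i\Gamma(y)$. The functions $X_iX_j\Gamma$ are
homogeneous of degree $-n$. Taylor's formula along a horizontal curve from
$0$ to $x$ therefore gives a constant $R_0>1$ such that
\begin{equation}\label{taylor}
\Gamma(y^{-1})-\Gamma(y^{-1}x)=\sum_{i=1}^mx_i\,\tX_i\Gamma(y)
+O\big(\rho(x)^2\rho(y)^{-n}\big)
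\end{equation}
whenever $\rho(y)\ge R_0\rho(x)$. Thus the integrand in \eqref{pot} is
$O(\rho(y)^{\alpha-1-n})$ at infinity, and the integral converges because
$\alpha<1$. It converges near $y=0$ because $\alpha>0$. The function $w$
is continuous and homogeneous of degree $\alpha$, and $\Dz w=f$. By
hypoellipticity it is smooth away from $0$, so
\begin{equation}\label{gradw}
|\nz w|+|\tilde\nabla_0w|\le C_\alpha\,\rho^{\alpha-1}\le C'_\alpha|x_H|^{\alpha-1}.
\end{equation}

\medskip
{\bf 2.} Let $\rho(x)=1$. The part of \eqref{pot} over $\{\rho\le R_0\}$
is bounded uniformly in $x$ and in $\alpha\in[1/2,1)$. So is the
contribution of the error term in \eqref{taylor}, because
$f\le C\rho^{-1}$ on $\{\rho>R_0\}$. For $i\ge2$ the integral of
$f\,\tX_i\Gamma$ over $\{\rho>R_0\}$ vanishes, by \eqref{signs} and the
$S$-invariance of $f$. For $i=1$, polar coordinates give
\[
\int_{\{\rho>R_0\}}fK\,dy=c_g\int_{R_0}^\infty s^{\alpha-2}\,ds
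=\frac{c_gR_0^{\alpha-1}}{1-\alpha}.
\]
Here $c_g$ does not depend on $\alpha$, and $c_g>0$ since $K>0$ on $F$.
Consequently
\[
w(x)=\frac{c_gR_0^{\alpha-1}}{1-\alpha}\,x_1+O(1)\qquad\text{on }\{\rho=1\},
\]
uniformly as $\alpha\to1$. On $F$ the coordinate $x_1$ has a positive
minimum. Hence, for $\alpha$ close to $1$, the function $w$ takes both
signs and is positive on $F$. By homogeneity,
\begin{equation}\label{wsign}
f\ge0\ \text{ in }H\setminus\{0\},\qquad f=0\ \text{ on }\{w\le0\}\setminus\{0\}.
\end{equation}

\medskip
{\bf 3.} Let $\zeta:\R\to\R$ be smooth and convex, with $\zeta=0$ on
$(-\infty,0]$. Away from the origin, \eqref{wsign} yields
\[
\Dz\,\zeta(\pm w)=\zeta''(\pm w)|\nz w|^2\pm\zeta'(\pm w)f\ge0 .
\]
Letting $\zeta(s)\to s^+$ uniformly, we see that $w^\pm$ are subharmonic
in $H\setminus\{0\}$. Cutting off a test function in $\{\rho<\e\}$
produces an error $O(\e^{\alpha+n-2})$, so they are subharmonic in all of
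$H$.

\medskip
{\bf 4.} By \eqref{pull}, the function $w\circ\pi$ on $G$ is continuous,
homogeneous of degree $\alpha$ and in $W^{1,2}_{loc}$, and its positive
and negative parts are subharmonic. It satisfies the last bound in
\eqref{gradw}, and $|x_H|^{2\alpha-2}$ is locally integrable since
$m\ge2$. For either gradient, the integrals in \eqref{Phi} over
$B_1\setminus B_{1/2}$ are therefore finite. They are positive because
$u_1$ and $u_2$ are homogeneous and not constant. Summing over dyadic
annuli, each integral over $B_r$ equals $c_ir^{2\alpha}$ with
$0<c_i<\infty$.
\end{proof}

\section{Existence of non-Lipschitz minimizers}

We now show that \eqref{dini} cannot be replaced with continuity in
Theorem \ref{lip}. Throughout this section $q_-=0$ and $q_+=q$.

\begin{thrm}\label{nonlip}
Let $G$ be a non-abelian Carnot group. There exist a continuous function
$q:G\to[1,2]$, a minimizer $u$ in a neighborhood of $0$, and $c>0$, such
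that $u(0)=0$ and
\[
\frac{u(\exp sX_1)}{s}\ge c\Big(\log\frac1{|s|}\Big)^{3/8}
\qquad\text{for all small }s\ne0 .
\]
In particular neither $u^+$ nor $u^-$ is Lipschitz near $0$.
\end{thrm}

The proof needs three lemmas. The first two are set in the group $H$.

\subsection{The slope at a given scale}
Fix a smooth non-decreasing function $\xi$ with $\xi=0$ on $[0,1/2]$ and
$\xi=1$ on $[1,\infty)$. Let $\Gamma_r$ be the smooth function of $\rho$
determined by
\[
d\Gamma_r=\xi(\rho/r)\,d\Gamma,\qquad \Gamma_r=\Gamma\ \text{ on }\{\rho\ge r\}.
\]
Then $\varphi_r=-\Dz\Gamma_r$ is smooth and supported in
$\{r/2\le\rho\le r\}$. It has integral one, since $\Gamma_r-\Gamma$ has
compact support, and $\varphi_r=r^{-n}\varphi_1\circ\delta_{1/r}$. We
define the slope of a continuous function $u$ at scale $r$ as the average
of its right invariant derivative,
\[
a_u(r)=\langle\tX_1u,\varphi_r\rangle=-\int_Hu\,\tX_1\varphi_r\,dx .
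\]
The function $x_1$ has slope $1$ at every scale. If
$u_r=r^{-1}u\circ\delta_r$, then $a_u(rs)=a_{u_r}(s)$.

\begin{lemma}\label{slope}
Let $\Theta=\xi(2\rho)-\xi(\rho)$. This function is non-negative and
supported in $\{1/4\le\rho\le1\}$. If $u$ is continuous near
$\{\rho\le1\}$, then
\[
a_u(1/2)-a_u(1)=\langle\Dz u,\Theta K\rangle .
\]
\end{lemma}

\begin{proof}
We have $\tX_1(\Gamma_{1/2}-\Gamma_1)=\Theta K$. Hence \eqref{comm} gives
\[
-\tX_1(\varphi_{1/2}-\varphi_1)=\tX_1\Dz(\Gamma_{1/2}-\Gamma_1)=\Dz(\Theta K).
\]
Multiply by $u$ and integrate.
\end{proof}

\subsection{The sub-Laplacian of a steep minimizer}
Let $D=\{\rho\le2\}$ and
\[
U=\{1/8<\rho<2,\ |x_1|<c_1\},
\]
where $c_1>0$ is so small that $\bar U$ does not meet the line
$\exp(\R X_1)$. The next lemma is a quantitative form of the free boundary
condition $|\nz u^+|^2-|\nz u^-|^2=q$.

\begin{lemma}\label{steep}
Let $u$ be a minimizer in a neighborhood of $D$, with $1\le q\le2$,
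$q\in C^1(U)$ and $|\nz q|\le C_0$ in $U$. Suppose that for some $a\ge1$
\begin{equation}\label{close}
\sup_D|u-ax_1|\le C_0,\qquad \|\nz u-ae_1\|_{L^6(D)}\le C_0 .
\end{equation}
Then for every $\phi\in C_c^\infty(U)$
\[
\Big|2a\langle\Dz u,\phi\rangle-\int_\Pi q\phi\Big|\le Ca^{-1/2},
\]
where $C$ depends only on $H$, $C_0$ and $\phi$.
\end{lemma}

\begin{proof}
Every test function is a difference of two non-negative ones, so we may
assume $\phi\ge0$. Let $\eta=\pm a^{-2}$ and
\[
\tau=\chi_{\{u+\eta\phi>0\}}-\chi_{\{u>0\}},\qquad Y=\{\tau\ne0\}.
\]
On $Y$ the function $\tau$ equals the sign of $\eta$. Comparing $u$ with
$u+\eta\phi$ we obtain
\begin{equation}\label{var}
0\le-2\eta\langle\Dz u,\phi\rangle+\eta^2\int|\nz\phi|^2+\int q\tau .
\end{equation}

To compute the last term put $z=(u+\eta\phi)^+-u^+$. This function has
compact support in $U$, satisfies $|z|\le|\eta|\phi$, and
\[
X_1z=\tau X_1u+\eta\chi_{\{u+\eta\phi>0\}}X_1\phi .
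\]
Since $\int X_1(qz)=0$, it follows that
\[
\int q\tau X_1u=-\int zX_1q-\eta\int_{\{u+\eta\phi>0\}}qX_1\phi .
\]
By \eqref{close}, outside a strip $\{|x_1|\le C/a\}$ both $u$ and
$u+\eta\phi$ have the sign of $x_1$, and so
$z=\eta\phi\chi_{\{x_1>0\}}$ there. Therefore
\[
\int q\tau X_1u=-\eta\int_{\{x_1>0\}}X_1(q\phi)+O(|\eta|/a)
=\eta\int_\Pi q\phi+O(|\eta|/a).
\]
By \eqref{close} and H\"older's inequality, replacing $X_1u$ with $a$
costs at most $C|Y|^{5/6}$. Thus
\begin{equation}\label{band}
a\int q\tau=\eta\int_\Pi q\phi+O(|\eta|/a)+O(|Y|^{5/6}).
\end{equation}
As $q\ge1$ and $\tau$ has constant sign, \eqref{band} implies
$a|Y|\le Ca^{-2}+C|Y|^{5/6}$. Hence $|Y|\le Ca^{-3}$, and the last error
in \eqref{band} is $O(|\eta|a^{-1/2})$. We multiply \eqref{var} by
$a/|\eta|$ and insert \eqref{band}, to find
\[
0\le\pm\Big(\int_\Pi q\phi-2a\langle\Dz u,\phi\rangle\Big)+Ca^{-1/2}.
\]
The two choices of sign give the claim.
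\end{proof}

\subsection{Lifting of minimizers}
The last lemma is a Steiner symmetrization along the fibers of $\pi$.

\begin{lemma}\label{lift}
If $u$ is a minimizer in $\Om\subset H$ with coefficient $q$, then
$u\circ\pi$ is a minimizer in $\pi^{-1}(\Om)$ with coefficient
$q\circ\pi$.
\end{lemma}

\begin{proof}
For $\psi\in W^{1,2}(H)$ with compact support in $\Om$, the change in
energy is
\[
\mathcal E_H(\psi)=\int_H2\nz u\cdot\nz\psi+|\nz\psi|^2
+q\big(\chi_{\{u+\psi>0\}}-\chi_{\{u>0\}}\big)\ \ge0 .
\]
Define $\mathcal E_G$ in the same way from $u\circ\pi$ and $q\circ\pi$.
Since $\mathcal E_G(\psi)=\mathcal E_G(\psi^+)+\mathcal E_G(-\psi^-)$, it
suffices to show that $\mathcal E_G(\pm\phi)\ge0$ for every $\phi\ge0$ in
$W^{1,2}(G)$ with compact support in $\pi^{-1}(\Om)$.

The group $Z$ is unimodular, so each fiber $Zx$ carries a well defined
translate of its Haar measure. These measures disintegrate the Haar
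measure of $G$, and right translations map them to one another. For
$y\in H$ let $s\mapsto\phi_s(y)$, $s>0$, be the decreasing rearrangement
of the restriction of $\phi$ to $\pi^{-1}(y)$. The functions $\phi_s$ are
supported in $\pi(\operatorname{supp}\phi)$ and vanish for large $s$.
Rearrangement does not increase $L^2$ distances (see
\cite[Theorem 3.5]{LL}). Hence for $h\in\R$
\begin{align*}
\int_0^\infty\!\!\int_H|\phi_s(y\exp hX_i)-\phi_s(y)|^2\,dy\,ds
&\le\int_G|\phi(x\exp hX_i)-\phi(x)|^2\,dx\\
&\le h^2\int_G|X_i\phi|^2 .
\end{align*}
It follows that $\phi_s\in W^{1,2}(H)$ for a.e.\ $s$, and
\[
\int_0^\infty\!\!\int_H|\nz\phi_s|^2\,dy\,ds\le\int_G|\nz\phi|^2 .
\]
By equimeasurability, $\int_0^\infty\phi_s(y)\,ds$ is the integral of
$\phi$ over $\pi^{-1}(y)$, and integration over the fibers commutes with
$X_i$. So the first term of $\mathcal E_G(\pm\phi)$ is the integral in $s$
of the first term of $\mathcal E_H(\pm\phi_s)$. The same holds for the
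third term, again by equimeasurability. Therefore
$\mathcal E_G(\pm\phi)\ge\int_0^\infty\mathcal E_H(\pm\phi_s)\,ds\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonlip}]
By Lemma \ref{lift} we may assume that $G=H$.

\medskip
{\bf 1.} We define the coefficient. Every $x\in H$ can be written uniquely
as $x=\exp(x_1X_1)P(x)$ with $P(x)\in\Pi$. The map $P$ is smooth, commutes
with $S$ and with dilations, and vanishes exactly on the line
$\exp(\R X_1)$. Let
\[
\gamma(s)=\big(\log(e+1/s)\big)^{-1/8},\qquad k_0=c_0\,\rho^{n-1}K .
\]
The function $k_0$ is homogeneous of degree zero, and we choose $c_0>0$ so
that $|k_0|\le1/2$. Put $q=3/2$ on the line $\exp(\R X_1)$, and elsewhere
\[
q(x)=\tfrac32+\gamma\big(\rho(P(x))\big)\,k_0(P(x)).
\]
Then $q$ is continuous and $1\le q\le2$. It is invariant under $S$ and
under left translation by $\exp(\R X_1)$. Since $s\gamma'(s)$ is bounded,
the functions $q_r=q\circ\delta_r$ satisfy $|\nz q_r|\le C$ in $U$,
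uniformly in $r$.

By Lemma \ref{kernel}, $\Theta K$ is odd in $x_H$, so
$\int_\Pi\Theta K=0$. The same lemma and homogeneity show that $\Theta K$
does not vanish identically on $\Pi$. As $\gamma$ is increasing, there is
$\kappa>0$ such that for all $r>0$
\begin{equation}\label{gain}
\int_\Pi q_r\Theta K=c_0\int_\Pi\gamma(r\rho)\,\rho^{n-1}\Theta K^2
\ge\kappa\,\gamma(r/4).
\end{equation}

\medskip
{\bf 2.} Fix $R_1\ge1$ with $D\subset B_{R_1}$, and let $R=1000R_1$. Let
$M$ be a large number; no constant below depends on it. The direct method
gives a function which minimizes $J(\cdot,B_R)$ in $Mx_1+W^{1,2}_0(B_R)$.
Because
\[
J(\max(u,v),B_R)+J(\min(u,v),B_R)=J(u,B_R)+J(v,B_R),
\]
the maximum of two such functions is again one. Taking the maximum over
an $S$-orbit, we obtain an $S$-invariant minimizer $u$.

Comparison with $Mx_1$ and \eqref{pyth} give
$\|\nz u-Me_1\|^2_{B_R}\le2$, and the Poincar\'e inequality gives
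$\|u-Mx_1\|_{B_R}\le C$. By Lemma \ref{bmo}(i),
\begin{equation}\label{osc}
\Osc(x,r)\le C\qquad\text{for }x\in B_{R/2},\ r\le R/4 .
\end{equation}
Lemma \ref{bmo}(ii) now shows that $|u-Mx_1|\le C$ in $B_1$. For large
$M$ there is therefore $s_0\in(-1,1)$ with $u(\exp s_0X_1)=0$.

We replace $u$ with $u(\exp(s_0X_1)\,\cdot)$. By the invariance of $q$,
this is a minimizer in $B_{R-1}$ for the same coefficient. It is still
$S$-invariant, since $S$ fixes $\exp(s_0X_1)$. Moreover $u(0)=0$,
$\|\nz u-Me_1\|_{B_{R_1}}\le C$, and $\Osc\le C$ on all balls contained in
$B_{100R_1}$ by \eqref{osc}.

\medskip
{\bf 3.} Write $a(r)=a_u(r)$. For $0<r\le1$ the function $u_r$ is a
minimizer in $B_{R-1}$ with coefficient $q_r$. By $S$-invariance, the mean
of $\nz u_r$ over $B_{R_1}$ has the form $be_1$. Lemma \ref{bmo}(ii) gives
\[
\sup_D|u_r-bx_1|+\|\nz u_r-be_1\|_{L^6(D)}\le C .
\]
The first bound implies $|a(r)-b|\le C$. Hence $a(1)\ge M-C$, and
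\begin{equation}\label{every}
\sup_D|u_r-a(r)x_1|+\|\nz u_r-a(r)e_1\|_{L^6(D)}\le C .
\end{equation}

Fix $\zeta\in C_c^\infty(-c_1,c_1)$ with $\zeta=1$ on $[-c_1/2,c_1/2]$.
By \eqref{every} there is a constant $a_*\ge1$ such that, when
$a(r)\ge a_*$, the zeros of $u_r$ in $D$ lie in $\{|x_1|<c_1/4\}$. Since
$u_r$ is harmonic away from its zeros, Lemma \ref{slope} then gives
\[
a(r/2)-a(r)=\langle\Dz u_r,\zeta(x_1)\Theta K\rangle .
\]
We apply Lemma \ref{steep} to $u_r$, with the fixed test function
$\phi=\zeta(x_1)\Theta K$, and use \eqref{gain}. The result is
\begin{equation}\label{rec}
2a(r)\big(a(r/2)-a(r)\big)\ge\kappa\,\gamma(r/4)-C_2\,a(r)^{-1/2}
\qquad\text{if }a(r)\ge a_* .
\end{equation}

\medskip
{\bf 4.} Let $a_j=a(2^{-j})$, and choose $c_2>0$ so that
$\kappa\gamma(2^{-j-2})\ge2c_2(j+1)^{-1/8}$ for all $j\ge0$. Since
$3/16>1/8$, we can take $M$ so large that $a_0\ge a_*$ and
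\[
C_2\big(a_0^2+c_2j^{3/4}\big)^{-1/4}\le c_2(j+1)^{-1/8}
\qquad\text{for all }j\ge0 .
\]
We claim that $a_j\ge(a_0^2+c_2j^{3/4})^{1/2}$ for all $j$. If this holds
for some $j$, then \eqref{rec} yields $a_{j+1}>a_j$ and
\[
a_{j+1}^2-a_j^2\ge2a_j(a_{j+1}-a_j)\ge c_2(j+1)^{-1/8}
\ge c_2\big((j+1)^{3/4}-j^{3/4}\big).
\]
The claim follows by induction, and so $a_j\ge\sqrt{c_2}\,j^{3/8}$.

Finally, given a small $s\ne0$, choose $j$ with
$2^{-j}\le\rho(\exp sX_1)<2^{1-j}$. Then $|s|$ is comparable to $2^{-j}$,
and \eqref{every} gives $|u(\exp sX_1)-a_js|\le C|s|$. Hence
$u(\exp sX_1)/s\ge\sqrt{c_2}\,j^{3/8}-C$, which proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ACF} H.~W. Alt, L.~A. Caffarelli and A. Friedman,
\emph{Variational problems with two phases and their free boundaries},
Trans. Amer. Math. Soc. 282 (1984), 431--461.

\bibitem{BLU} A. Bonfiglioli, E. Lanconelli and F. Uguzzoni,
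\emph{Stratified Lie groups and potential theory for their
sub-Laplacians}, Springer, 2007.

\bibitem{Buc} S.~M. Buckley, \emph{Inequalities of John--Nirenberg type in
doubling spaces}, J. Anal. Math. 79 (1999), 215--240.

\bibitem{CJK} L.~A. Caffarelli, D. Jerison and C.~E. Kenig, \emph{Some new
monotonicity theorems with applications to free boundary problems}, Ann.
of Math. 155 (2002), 369--404.

\bibitem{CC} L. Capogna and G. Citti, \emph{Generalized mean curvature
flow in Carnot groups}, Comm. Partial Differential Equations 34 (2009),
937--956.

\bibitem{DGP} D. Danielli, N. Garofalo and A. Petrosyan, \emph{The
sub-elliptic obstacle problem: $C^{1,\alpha}$ regularity of the free
boundary in Carnot groups of step two}, Adv. Math. 211 (2007), 485--516.

\bibitem{DT} G. David and T. Toro, \emph{Regularity of almost minimizers
with free boundary}, Calc. Var. Partial Differential Equations 54 (2015),
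455--524.

\bibitem{DS} D. De Silva and O. Savin, \emph{Lipschitz regularity of
solutions to two-phase free boundary problems}, Int. Math. Res. Not.
(2019), 2204--2222.

\bibitem{DK} S. Dipierro and A.~L. Karakhanyan, \emph{Stratification of
free boundary points for a two-phase variational problem}, Adv. Math. 328
(2018), 40--81.

\bibitem{FF} F. Ferrari and N. Forcillo, \emph{A counterexample to the
monotone increasing behavior of an Alt--Caffarelli--Friedman formula in
the Heisenberg group}, Rend. Lincei Mat. Appl. 34 (2023).

\bibitem{FFM} F. Ferrari, N. Forcillo and E.~M. Merlino, \emph{Regularity
for almost minimizers of a one-phase Bernoulli-type functional in Carnot
groups of step two}, arXiv:2311.02975.

\bibitem{FG} F. Ferrari and D. Giovagnoli, \emph{Some counterexamples to
Alt--Caffarelli--Friedman monotonicity formulas in Carnot groups}, Ann.
Mat. Pura Appl. 204 (2025).

\bibitem{FM} F. Ferrari and E.~M. Merlino, \emph{Lipschitz regularity for
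almost minimizers of a one-phase $p$-Bernoulli-type functional in Carnot
groups of step two}, arXiv:2407.00084.

\bibitem{Fol} G.~B. Folland, \emph{Subelliptic estimates and function
spaces on nilpotent Lie groups}, Ark. Mat. 13 (1975), 161--207.

\bibitem{FH} S. Friedland and W.~K. Hayman, \emph{Eigenvalue inequalities
for the Dirichlet problem on spheres and the growth of subharmonic
functions}, Comment. Math. Helv. 51 (1976), 133--161.

\bibitem{Gar} N. Garofalo, \emph{A note on monotonicity and Bochner
formulas in Carnot groups}, Proc. Roy. Soc. Edinburgh Sect. A 153 (2023).

\bibitem{HK} P. Haj{\l}asz and P. Koskela, \emph{Sobolev met Poincar\'e},
Mem. Amer. Math. Soc. 145 (2000), no. 688.

\bibitem{LL} E.~H. Lieb and M. Loss, \emph{Analysis}, second edition,
American Mathematical Society, 2001.

\end{thebibliography}
\end{document}
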